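\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ang}[1]{\langle #1\rangle}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}

\title[Critical points of the self-dual $U(r)$-Higgs energies]{Non-abelian vortices and the critical points of the self-dual $U(r)$-Higgs energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

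\begin{abstract}
We classify the finite-energy critical points on $\R^2$ of the self-dual $U(r)$-Higgs energies
$$E_\epsilon(\phi,\nabla)=\int\Big(|\nabla\phi|^2+\epsilon^2|F_\nabla|^2+\frac{|1-\phi\phi^*|^2}{4\epsilon^2}\Big),$$
where $\phi$ is a $k$-tuple of sections of a Hermitian bundle of rank $r$. Each of them is an orthogonal sum of a vortex, an antivortex and a vacuum, and its energy is an integer multiple of $2\pi$. This extends to all $r$ and $k$ the theorem of Taubes for $r=k=1$, and for $k=r$ it yields energy quantization on closed surfaces as $\epsilon\to0$. We also show that, for $r\ge2$, the abelian theory does not extend to higher dimensions. The limit energy of critical points can be diffuse, it can have non-integer density, and from dimension four on it can concentrate on a non-minimal submanifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A self-dual gauge theory has a distinguished class of critical points, namely the energy minimizers, which solve a first-order system. It is a basic problem to decide whether the second-order Euler--Lagrange equations have any other solution of finite energy. For the abelian Higgs model in the plane, Taubes proved that they do not \cite{Taubes80,JT}. For the best-known non-abelian theories the answer is the opposite one: there are non-minimal solutions both for monopoles on $\R^3$ \cite{Taubes82} and for instantons on $S^4$ \cite{SSU}.

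Taubes' theorem also governs the behavior of the abelian model on manifolds, as the length scale $\epsilon$ tends to zero. On surfaces, the energy concentrates at points \cite{HJS}. In any dimension $n$, Pigati and Stern showed that the energy measures of critical points with bounded energy subconverge to $2\pi$ times the weight of a stationary integral $(n-2)$-varifold \cite{PS}.

In this paper we determine how much of this picture holds for non-abelian vortices. Let $V\to M$ be a Hermitian vector bundle of rank $r$ over a Riemannian manifold. For a metric connection $\nabla$ on $V$ and a section $\phi$ of $\Hom(\C^k,V)$, the \emph{self-dual $U(r)$-Higgs energy} is
$$E_\epsilon(\phi,\nabla):=\int_M e_\epsilon(\phi,\nabla),\qquad
e_\epsilon(\phi,\nabla):=|\nabla\phi|^2+\epsilon^2|F_\nabla|^2+\frac{|1-\phi\phi^*|^2}{4\epsilon^2},$$
and its critical points are the solutions of
\begin{equation}\label{EL}
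\nabla^*\nabla\phi=\frac{(1-\phi\phi^*)\ph i}{2\epsilon^2},\qquad
\epsilon^2d_\nabla^*F_\nabla=\frac{\phi(\nabla\phi)^*-(\nabla\phi)\phi^*}{2}.
\end{equation}
On an oriented surface, write $F_\nabla=-iB\,d\mathrm{vol}$ and $\nabla_\pm:=\nabla_1\pm i\nabla_2$. A pair is called a \emph{vortex} (upper sign) or an \emph{antivortex} (lower sign) if
\begin{equation}\label{vortex}
\nabla_\pm\phi=0,\qquad \pm B=\frac{1-\phi\phi^*}{2\epsilon^2},
\end{equation}
and a \emph{vacuum} if $e_\epsilon\equiv0$. The first-order system \eqref{vortex} was studied in complex geometry in \cite{Bradlow,BDW}. It entered physics through \cite{HT,ABEKY}, and its solutions in the plane are now described by polynomial data \cite{EINOS,VW}. To our knowledge, no classification was available for the second-order system \eqref{EL} when $r\ge2$. Our main theorem provides one.

\begin{theorem}\label{thm.plane}
Let $(\phi,\nabla)$ be a smooth solution of \eqref{EL} on $\R^2$ with finite energy. Then there is a parallel orthogonal splitting $V=V_+\oplus V_-\oplus V_0$ such that the components $\phi_\alpha\in\Gamma(\Hom(\C^k,V_\alpha))$ of $\phi$ satisfy the following:
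\begin{enumerate}[(i)]
\item $\phi_+$ is a vortex, $\phi_-$ is an antivortex, and $\phi_0$ is a vacuum;
\item $\phi_\alpha\phi_\beta^*=0$ and $(\nabla\phi_\alpha)\phi_\beta^*=0$ whenever $\alpha\neq\beta$;
\item the energies of $\phi_+$ and $\phi_-$ are integer multiples of $2\pi$.
\end{enumerate}
Conversely, (i) and (ii) imply \eqref{EL}. If $k=r$, there is also a constant orthogonal splitting $\C^r=W_+\oplus W_-\oplus W_0$ with $\phi(W_\alpha)\subseteq V_\alpha$, so that the three components are completely decoupled.
\end{theorem}

\begin{remark}
Condition (ii) is the gauged version of the condition defining \emph{mixed pairs} among harmonic maps into Grassmannians \cite{BW}. For $k>r$ it does not force decoupling. For instance, the polynomials $p=(1,z,z^2)$ and $q=(z^2,-2z,1)$ satisfy $pq^T=p'q^T=0$. Hence the rank-one vortex determined by $p$ (see \cite{VW}) and the conjugate of the one determined by $q$ add up to a solution with $r=2$ and $k=3$.
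\end{remark}

Taubes' proof rests on the pointwise bound $|B|\le(1-|\phi|^2)/(2\epsilon^2)$, together with an integral identity forcing equality. We follow the same plan, with two differences. First, the bound is replaced by a pair of inequalities between Hermitian matrices. Second, equality now says only that the product of two nonnegative matrices vanishes. We extract the splitting from this by a strong maximum principle for tensors, as in Hamilton's work \cite{Hamilton}.

As a consequence, the abelian quantization phenomenon persists in dimension two. We write $\mu_\epsilon:=e_\epsilon(\phi_\epsilon,\nabla_\epsilon)\,d\mathrm{vol}$ for the energy measure.

\begin{theorem}\label{thm.surf}
Let $k=r$, and let $(\phi_\epsilon,\nabla_\epsilon)$ be smooth critical points of $E_\epsilon$ on a closed, connected, oriented surface, with $E_\epsilon\le\Lambda$ and $\epsilon\to0$. Then, along a subsequence,
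$$\mu_\epsilon\rightharpoonup^*2\pi\sum_{i=1}^l d_i\delta_{p_i}$$
for finitely many points $p_i$ and positive integers $d_i$.
\end{theorem}

In the abelian case, quantization in the plane is the source of integrality in all dimensions, so one might expect the theorem of \cite{PS} to hold in every rank. However, rectifiability, integrality and stationarity all fail.

\begin{theorem}\label{thm.high}
Let $k\ge r\ge2$ and $n\ge3$. Each of the following measures $\mu$ is the weak-$*$ limit of the energy measures of a sequence of smooth critical points of $E_\epsilon$ on a closed $n$-manifold $M$, with $\epsilon\to0$:
\begin{enumerate}[(i)]
\item a positive multiple of the volume measure, where $M$ is a flat torus;
\item $\theta\,\mathcal H^{n-2}|_\Gamma$ for some constant $\theta\in(2\pi,4\pi)$, where $M$ is a flat torus and $\Gamma$ is a flat subtorus;
\item if $n\ge4$, a measure $\theta\,\mathcal H^{n-2}|_\Gamma$ with $\theta\in(2\pi,4\pi)$, where $M$ is a torus with a smooth metric and $\Gamma$ is an embedded torus whose mean curvature vanishes nowhere.
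\end{enumerate}
\end{theorem}

Both constructions use mechanisms known in physics. The solutions in (i) are modeled on a dilute lattice of sphalerons \cite{KM}. Those in (ii) and (iii) are vortex sheets whose internal orientation rotates at frequency $1/\epsilon$, like the twisted strings of \cite{FLS}. We obtain all of them by direct minimization in symmetry classes, and use no results from those papers.

\begin{remark}
We do not address whether a non-minimal limit can occur for $n=3$. Nor do we treat the analog of Theorem \ref{thm.surf} for $k>r$, where harmonic maps into the Grassmannian are expected to appear in the limit.
\end{remark}

\subsection{Outline of the paper}
Section \ref{sec.pre} fixes notation and derives the B\"ochner formulae. In Section \ref{sec.disc} we prove the matrix inequalities and the resulting estimates for the energy density. Theorems \ref{thm.plane} and \ref{thm.surf} are proved in Sections \ref{sec.plane} and \ref{sec.surf}. Sections \ref{sec.diffuse} and \ref{sec.twist}, which can be read independently of the two-dimensional results, contain the constructions for Theorem \ref{thm.high}.

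\section{Preliminaries and notation}\label{sec.pre}

For a linear map $T$ we write $|T|^2=\tr(TT^*)$, while $\|T\|$ is the operator norm. Also, $|F_\nabla|^2=\sum_{i<j}|F_\nabla(e_i,e_j)|^2$ and $\Delta=-\nabla^*\nabla$.

We will use the following results of Uhlenbeck \cite{Uhl}, valid in dimension at most three.
\begin{itemize}
\item On a ball, a connection with small curvature in $L^2$ has a Coulomb gauge $d+A$ with $\|A\|_{W^{1,2}}\le C\|F\|_{L^2}$.
\item On a closed manifold, a sequence of connections with curvature bounded in $L^2$ has a subsequence which converges weakly in $W^{1,2}$, after $W^{2,2}$ changes of gauge.
\end{itemize}
In a Coulomb gauge the system \eqref{EL} is elliptic, and in these dimensions it is subcritical. Hence its $W^{1,2}$ solutions are smooth after a change of gauge, and solutions with locally bounded energy (for a fixed $\epsilon$) are smoothly precompact modulo gauge.

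\subsection{B\"ochner formulae}
From here until the end of Section \ref{sec.surf}, we work on an oriented surface with Gauss curvature $K$. Replacing the metric $g$ by $\epsilon^{-2}g$ does not change the energy measure, so we assume that $\epsilon=1$. We set
$$m:=\tfrac12(1-\phi\phi^*),\qquad Z_\pm:=m\mp B,\qquad \psi_\pm:=\nabla_\pm\phi.$$
Thus $m$, $B$ and $Z_\pm$ are Hermitian endomorphisms of $V$, and
$$e:=e_1=|\nabla\phi|^2+|B|^2+|m|^2,\qquad |\psi_+|^2+|\psi_-|^2=2|\nabla\phi|^2.$$
We call $Z_+$ and $Z_-$ the \emph{discrepancies}. Computations are done in an oriented orthonormal frame which is parallel at the point considered. Since $[\nabla_1,\nabla_2]\phi=-iB\phi$, the system \eqref{EL} reads
\begin{equation}\label{EL2}
\Delta\phi=-m\phi,\qquad \nabla_2B=J_1,\qquad\nabla_1B=-J_2,
\end{equation}
where $J_j:=\frac i2\big(\phi(\nabla_j\phi)^*-(\nabla_j\phi)\phi^*\big)$.

\begin{lemma}
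For either choice of sign, \eqref{EL2} is equivalent to
\begin{equation}\label{first}
\nabla_\mp\psi_\pm=-Z_\pm\phi,\qquad \nabla_\pm Z_\pm=-\psi_\pm\phi^*.
\end{equation}
Moreover, any solution satisfies
\begin{align}
\Delta Z_\pm&=\tfrac12(\phi\phi^*Z_\pm+Z_\pm\phi\phi^*)-\psi_\pm\psi_\pm^*,\label{Zboch}\\
\Delta\psi_\pm&=\psi_\pm\phi^*\phi+(\pm2B-m+K)\psi_\pm.\label{psiboch}
\end{align}
\end{lemma}

\begin{proof}
Reversing the orientation exchanges the two signs, so we consider only the upper one. We have $\nabla_-\psi_+=\Delta\phi+B\phi$, which shows that the first equations in \eqref{EL2} and \eqref{first} are equivalent. Next, $\nabla_+(\phi^*)=\psi_-^*$, so that
$$\nabla_+m=-\tfrac12(\psi_+\phi^*+\phi\psi_-^*).$$
As $\nabla_jB$ and $J_j$ are Hermitian, the last two equations in \eqref{EL2} amount to
$$\nabla_+B=i(J_1+iJ_2)=\tfrac12(\psi_+\phi^*-\phi\psi_-^*).$$
Subtracting, we obtain the second equation in \eqref{first}.

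Applying $\nabla_-$ to this equation gives
$$\Delta Z_++[B,Z_+]=Z_+\phi\phi^*-\psi_+\psi_+^*,$$
and \eqref{Zboch} is the Hermitian part of this identity. Finally, applying $\nabla_+$ to the first equation in \eqref{first} gives
$$(\Delta-B-K)\psi_+=\psi_+\phi^*\phi-Z_+\psi_+,$$
which is \eqref{psiboch}.
\end{proof}

In particular, vortices and antivortices are critical points. Averaging the two identities \eqref{Zboch}, we also find
\begin{equation}\label{mboch}
\Delta m=\tfrac12(\phi\phi^*m+m\phi\phi^*)-\tfrac12(\psi_+\psi_+^*+\psi_-\psi_-^*).
\end{equation}

\section{Matrix discrepancy bounds}\label{sec.disc}

\subsection{A maximum principle}
The structure of \eqref{Zboch} that we need is isolated in the next lemma.

\begin{lemma}\label{lem.max}
On a connected surface, let $Z,P,Q$ be smooth Hermitian endomorphisms of $V$ with $P,Q\ge0$ and
$$\Delta Z=\tfrac12(PZ+ZP)-Q.$$
Let $\lambda_1\le\dots\le\lambda_r$ be the eigenvalues of $Z$.
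\begin{enumerate}[(i)]
\item The function $\lambda_1^-:=\max\{-\lambda_1,0\}$ is subharmonic. If it is a positive constant, then $P$ has a nontrivial kernel at every point.
\item If $Z\ge0$, then $\ker Z$ is a parallel subbundle, and $Q$ vanishes on it.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a point $p$ and an orthonormal basis $(v_i)$ with $Z(p)v_i=\lambda_i(p)v_i$. Extend it by parallel transport along the geodesics issuing from $p$, so that $\nabla v_i=0$ and $\Delta v_i=0$ at $p$. The functions $h_i:=\ang{Zv_i,v_i}$ then satisfy
\begin{equation}\label{barrier}
\Delta h_i=\lambda_i\ang{Pv_i,v_i}-\ang{Qv_i,v_i}\quad\text{at }p.
\end{equation}
By the variational characterization of eigenvalues, $h_1+\dots+h_l$ touches $s_l:=\lambda_1+\dots+\lambda_l$ from above at $p$.

If $\lambda_1(p)<0$, then $-h_1$ touches $\lambda_1^-$ from below at $p$, and $\Delta(-h_1)(p)\ge0$. If $\lambda_1(p)\ge0$, the zero function has the same properties. Hence the continuous function $\lambda_1^-$ is subharmonic. If it is a positive constant, then $h_1$ has a local minimum at $p$, and \eqref{barrier} forces $\ang{Pv_1,v_1}=0$ there. This proves (i).

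If $Z\ge0$, then \eqref{barrier} gives $\Delta s_l\le\|P\|s_l$ in the barrier sense. By the strong maximum principle \cite{Calabi}, each $s_l$ is either positive everywhere or identically zero. Thus $\ker Z$ has constant rank. Let $v$ be a local section of it. Differentiating $Zv=0$ gives $(\nabla_jZ)v=-Z\nabla_jv$, and therefore
$$0=\ang{\Delta(Zv),v}=\ang{(\Delta Z)v,v}+2\sum_j\ang{\nabla_jv,(\nabla_jZ)v}
=-\ang{Qv,v}-2\sum_j\ang{\nabla_jv,Z\nabla_jv}.$$
Both terms on the right are nonpositive, so $Qv=0$ and $\nabla_jv\in\ker Z$.
\end{proof}

\begin{proposition}\label{prop.disc}
Let $(\phi,\nabla)$ be a critical point of $E_1$. Assume either that the surface is $\R^2$ and the energy is finite, or that the surface is closed and connected, with area greater than $4E_1(\phi,\nabla)$. Then $Z_\pm\ge0$, that is,
$$-m\le B\le m.$$
In particular, $0\le m\le\frac12$, $\|B\|\le\|m\|$, and $|m|^2-|B|^2=\tr(Z_+Z_-)\ge0$.
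\end{proposition}

\begin{proof}
We apply Lemma \ref{lem.max}(i) to $Z=Z_\pm$, with $P=\phi\phi^*$ and $Q=\psi_\pm\psi_\pm^*$. In the plane, $\lambda_1^-\le|Z|$ belongs to $L^2$, so it vanishes by the mean value inequality on large disks. On a closed surface, $\lambda_1^-$ is constant. If it were positive, then $\phi\phi^*$ would be singular everywhere, giving $e\ge|m|^2\ge\frac14$. This contradicts the assumption on the area.
\end{proof}

\subsection{Bounds for the energy density}
Let $f:=|\nabla\phi|^2+|m|^2$. Under the hypotheses of Proposition \ref{prop.disc}, we have $f\le e\le2f$.

\begin{corollary}\label{cor.f}
Assume in addition that $|K|\le\frac14$. Then $\Delta f\ge-5f$. If $k=r$, we also have
\begin{equation}\label{massive}
\Delta f\ge f\quad\text{on the set }\{\|m\|\le\tfrac1{24}\}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\gamma\ge0$ be the smallest among the eigenvalues of $\phi\phi^*$ and $\phi^*\phi$. From \eqref{psiboch} and \eqref{mboch} we get
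$$\tfrac12\Delta|\nabla\phi|^2\ge(\gamma-3\|m\|-|K|)|\nabla\phi|^2,\qquad
\tfrac12\Delta|m|^2\ge\gamma|m|^2-\|m\||\nabla\phi|^2.$$
Hence $\frac12\Delta f\ge(\gamma-4\|m\|-\frac14)f$. The first claim follows from $\|m\|\le\frac12$. For the second, note that $\gamma=1-2\|m\|$ when $k=r$.
\end{proof}

If the injectivity radius is at least $1$, the mean value inequality for subsolutions now gives
\begin{equation}\label{meanvalue}
f(p)\le C\int_{B_1(p)}f.
\end{equation}

\section{Entire solutions and proof of Theorem \ref{thm.plane}}\label{sec.plane}

In this section $(\phi,\nabla)$ is a critical point of $E_1$ on $\R^2$ with finite energy.

\subsection{The splitting}

\begin{proposition}\label{prop.product}
We have $Z_+Z_-=0$.
\end{proposition}

\begin{proof}
Consider the stress-energy tensor
$$T_{ij}:=(|\nabla\phi|^2+|m|^2-|B|^2)\delta_{ij}-2\re\ang{\nabla_i\phi,\nabla_j\phi}.$$
By \eqref{EL2} we have
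$$2\re\ang{\Delta\phi,\nabla_1\phi}=\partial_1|m|^2,\qquad
2\re\ang{\nabla_2\phi,[\nabla_1,\nabla_2]\phi}=-2\tr(BJ_2)=\partial_1|B|^2.$$
Therefore $\sum_i\partial_iT_{i1}=0$, and in the same way $\sum_i\partial_iT_{i2}=0$. We test this with the vector field $\chi(x/R)x$, where $\chi$ is a cutoff function equal to $1$ near the origin. Since $T\in L^1$, letting $R\to\infty$ gives
$$0=\int\tr T=2\int\tr(Z_+Z_-).$$
For nonnegative matrices, $\tr(Z_+Z_-)=|Z_+^{1/2}Z_-^{1/2}|^2$, and the claim follows.
\end{proof}

We now define
$$V_+:=\im Z_-,\qquad V_-:=\im Z_+,\qquad V_0:=\ker Z_+\cap\ker Z_-.$$
These are parallel subbundles by Lemma \ref{lem.max}(ii). By Proposition \ref{prop.product} they are mutually orthogonal, and $\ker Z_\pm=V_\pm\oplus V_0$. The endomorphisms $Z_\pm$, and hence $m$ and $B$, are block diagonal with respect to this splitting. For $m$, this means that $\phi_\alpha\phi_\beta^*=0$ when $\alpha\ne\beta$. As the splitting is parallel, $\nabla_\pm Z_\pm=-\psi_\pm\phi^*$ is block diagonal too. This gives $(\nabla_\pm\phi_\alpha)\phi_\beta^*=0$ for both signs, which proves (ii).

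Lemma \ref{lem.max}(ii) also says that $\psi_\pm^*$ vanishes on $\ker Z_\pm$. In other words,
$$\nabla_\pm\phi_\pm=0,\qquad\nabla_+\phi_0=\nabla_-\phi_0=0.$$
Since $B=\pm m$ on $V_\pm$ and $B=m=0$ on $V_0$, we obtain (i).

Conversely, suppose that (i) and (ii) hold. Then $Z_+$ and $\psi_+\phi^*$ are block diagonal, so \eqref{first} reduces to the same system for each of the three components. It holds for each of them by (i).

\subsection{Quantization}
It suffices to prove (iii) for $\phi_+$. We may then assume that $V=V_+\neq0$, so that $\psi_+=0$ and $B=m\ge0$. By \eqref{meanvalue}, $m\to0$ at infinity.

We will use an elementary observation twice. If $y$ is smooth and bounded outside a compact set, then its circular average $\bar y$ is bounded, so $R_j\bar y'(R_j)\to0$ along some sequence $R_j\to\infty$. When the distribution $\Delta y$ is a measure, this says that $\int_{B_{R_j}}\Delta y\to0$.

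The trace of \eqref{mboch} reads $e=\tr m-\Delta\tr m$. Taking $y=\tr m$, and recalling that $\tr m\ge0$, we deduce
\begin{equation}\label{flux}
E_1(\phi,\nabla)=\int\tr m=\int\tr B.
\end{equation}
Next, $s:=\Lambda^r\phi$ is a tuple of holomorphic sections of $\det V$, and $|s|^2=\det(\phi\phi^*)\to1$ at infinity. Write $s=\sigma p$, where $\sigma$ is a holomorphic frame of $\det V$ and $p:\C\to\C^N$ is entire. Then $\Delta\log|\sigma|=-\tr B$, and the Poincar\'e--Lelong formula gives
$$\Delta\log|s|=-\tr B+2\pi\sum_{z}\operatorname{ord}_z(p)\,\delta_z+[p]^*\omega.$$
Here the sum is finite, and $\omega$ is the Fubini--Study form on $\mathbb{CP}^{N-1}$, normalized so that lines have area $2\pi$. Taking $y=\log|s|$, we conclude that
$$\int\tr B=2\pi\sum_z\operatorname{ord}_z(p)+\int[p]^*\omega.$$
In particular, the holomorphic map $[p]$ has finite area. It thus extends across infinity, and its area is $2\pi$ times its degree. Together with \eqref{flux}, this proves (iii).

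\subsection{The case $k=r$}
We return to a general solution. We have just seen that $\det(\phi_\pm\phi_\pm^*)$ has finitely many zeros. Hence, by (ii), $\phi$ is invertible outside a finite set. On the complement of this set, which is connected, the spaces $W_\alpha:=\im\phi_\alpha^*$ form an orthogonal splitting of $\C^r$.

For a section $v$ of $V_\alpha$ and $\beta\ne\alpha$, (ii) gives $\phi_\beta\,d(\phi_\alpha^*v)=0$. So the derivative of $\phi_\alpha^*v$ takes values in $W_\alpha$, and $W_\alpha$ is constant. Finally, $\phi_\beta$ vanishes on $W_\alpha$ for $\beta\neq\alpha$, so that $\phi(W_\alpha)\subseteq V_\alpha$. The proof of Theorem \ref{thm.plane} is complete.

\section{Clearing-out and quantization on surfaces}\label{sec.surf}

In this section we prove Theorem \ref{thm.surf}. We work in the metric $\epsilon^{-2}g$. Its area and injectivity radius tend to infinity and its curvature tends to zero, so the results of Section \ref{sec.disc} apply for small $\epsilon$.

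Let $S_\epsilon:=\{\|m\|>\frac1{24}\}$. By \eqref{meanvalue}, every unit ball centered in $S_\epsilon$ carries energy at least $c>0$. Hence $S_\epsilon$ is covered by at most $\Lambda/c$ balls of radius $2$ centered in $S_\epsilon$. We pass to a subsequence and group together the centers which stay at bounded distance. This produces a radius $R_0$ and points $p_1^\epsilon,\dots,p_l^\epsilon\in S_\epsilon$, whose mutual distances diverge, such that
$$S_\epsilon\subseteq\bigcup_iB_{R_0}(p_i^\epsilon).$$

Around each $p_i^\epsilon$, the pairs subconverge smoothly modulo gauge to a solution on $\R^2$ with finite energy and $m(0)\ne0$. By Theorem \ref{thm.plane}, its energy is $2\pi d_i$ for a positive integer $d_i$.

It remains to check that there is no energy elsewhere. Given $R>R_0$, let $\eta\ge0$ vanish on the balls $B_R(p_i^\epsilon)$ and equal $1$ outside the balls $B_{R+1}(p_i^\epsilon)$, with $|\Delta\eta|\le C$. By \eqref{massive},
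$$\int\eta f\le\int\eta\,\Delta f=\int f\,\Delta\eta\le C\sum_i\int_{B_{R+1}(p_i^\epsilon)\setminus B_R(p_i^\epsilon)}f.$$
The limit solutions have finite energy, so the right-hand side tends to zero when we let $\epsilon\to0$ and then $R\to\infty$. As $e\le2f$, the theorem follows with $p_i:=\lim p_i^\epsilon$. \qed

\section{Diffuse limits}\label{sec.diffuse}

We begin the proof of Theorem \ref{thm.high} with two reductions. A solution of \eqref{EL} remains a solution, with the same energy density, if we append zero columns to $\phi$. The same is true if we take its direct sum with the vacuum $\phi=1$ on a trivial bundle, using new columns. We can therefore assume that $k=r=2$. Also, for (i) it suffices to treat $n=3$, since we can pull back to the product with a flat torus.

Let $T:=\R^3/\Z^3$, $V:=T\times\C^2$ and $\iota(x):=-x$. We consider triples $(\phi,A,\tau)$, with $\phi,A\in W^{1,2}$ and $\tau\in W^{2,2}(T,U(2))\subset C^0$, such that
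\begin{equation}\label{equiv}
\tau\,\iota^*\tau=1,\qquad\tau(0)=-1,\qquad\phi=\tau\,\iota^*\phi,\qquad d\tau=\tau\,\iota^*A-A\tau.
\end{equation}
Thus $\tau$ is a lift of $\iota$ which preserves $(\phi,d+A)$ and acts as $-1$ on the fiber over the origin. These conditions are gauge invariant, with a gauge transformation $\gamma$ acting by $\tau\mapsto\gamma\,\tau\,(\iota^*\gamma)^{-1}$.

\begin{proposition}\label{prop.sph}
There are constants $c,C>0$ such that, for all small $\delta>0$, the energy $E_\delta$ has a smooth critical point on $T$ with $c\delta\le E_\delta\le C\delta$.
\end{proposition}

\begin{proof}
We minimize $E_\delta$ among the triples satisfying \eqref{equiv}.

\emph{Upper bound.} On $\R^3$, let
$$\tau_0(x):=\exp\Big(i\chi(|x|)\sum_j\frac{x_j}{|x|}\sigma_j\Big),\qquad A_0:=-\tfrac12\,d\tau_0\,\tau_0^{-1},\qquad\phi_0:=\eta(|x|)\,1.$$
Here $\sigma_j$ are the Pauli matrices, $\chi=\pi$ near $0$ and $\chi=0$ on $[\frac12,\infty)$, while $\eta=0$ on $[0,\frac12]$ and $\eta=1$ on $[1,\infty)$. The connection $d+A_0$ is the average of $d$ and its image under $\tau_0$, so \eqref{equiv} holds. Outside the unit ball the triple equals $(1,0,1)$. Shrinking it by the factor $\delta$ gives a competitor on $T$ with $E_\delta=C\delta$.

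\emph{Lower bound.} Suppose that $E_\delta/\delta\to0$ along a sequence of admissible triples, with $\delta<\frac12$. After dilating $B_\delta$ to $B_1$, their energy $E_1$ on $B_1$ tends to zero. In the Coulomb gauge, $A\to0$ in $W^{1,2}(B_1)$. Since $\phi$ is bounded in $L^4$, we get $d\phi\to0$ in $L^2$, and so $\phi$ subconverges to a constant unitary matrix $\phi_\infty$. By \eqref{equiv}, $d\tau\to0$ in $L^6$, and hence $\tau\to-1$ uniformly. But then $\phi_\infty=-\phi_\infty$, which is absurd.

\emph{Existence.} Along a minimizing sequence we may assume, after changes of gauge, that $A$ is bounded in $W^{1,2}$. As $\phi$ is bounded in $L^4$, it is bounded in $W^{1,2}$. The last equation in \eqref{equiv} bounds $\tau$ in $W^{2,2}$, which embeds compactly in $C^0$. Hence \eqref{equiv} passes to a weak limit, which is a minimizer by lower semicontinuity.

The first variation at the minimizer is invariant under the involution defined by $\tau$, and it vanishes on invariant variations. Averaging an arbitrary variation with its image, we see that it vanishes identically.
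\end{proof}

Now take $\delta:=j^{-2}$, and pull back the solution given by Proposition \ref{prop.sph} under the covering map $x\mapsto jx$ of $T$. The result is a critical point of $E_\epsilon$ with $\epsilon=\delta/j$, and its energy is $j^2E_\delta\in[c,C]$. Its energy measure is invariant under translations by $j^{-1}\Z^3$. Any subsequential limit as $j\to\infty$ is therefore a positive multiple of the volume measure. This proves Theorem \ref{thm.high}(i).

\section{Twisted vortex sheets}\label{sec.twist}

\subsection{Dimensional reduction}
Let $\Sigma:=\R^2/\Z^2$ and $M:=\Sigma\times(\R/2\pi\Z)^{n-2}$, with the metric
$$g=dx_1^2+dx_2^2+a^2dt_1^2+b^2dt_2^2+dt_3^2+\dots+dt_{n-2}^2.$$
Here $a,b$ are smooth positive functions on $\Sigma$; if $n=3$, there is no variable $t_2$ and we set $b:=1$. We let $h:=ab$ and $s:=1/a$, and assume that
\begin{equation}\label{hs}
s\le\tfrac14,\qquad\max h\le\tfrac32\min h.
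\end{equation}

A \emph{configuration} on $\Sigma$ consists of two Hermitian line bundles $L_1,L_2$ with metric connections $\nabla^1,\nabla^2$, together with sections $u,v,w$ of $L_1$, $L_2$ and $L_1\otimes\bar L_2$, all of class $W^{1,2}$. Its \emph{degree} is $(\deg L_1,\deg L_2)$. For $\epsilon=1/j$, with $j$ a positive integer, it defines a pair on the pullback of $L_1\oplus L_2$ to $M$, namely
\begin{equation}\label{ansatz}
\phi=\begin{pmatrix}u&0\\0&v\end{pmatrix}e^{ijt_1\sigma_1},\qquad
\nabla=\nabla^1\oplus\nabla^2-ij\begin{pmatrix}0&w\\\bar w&0\end{pmatrix}dt_1,\qquad
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
A direct computation gives $e_\epsilon(\phi,\nabla)=e_u+e_v+s^2e_w$. Here $e_u:=e_\epsilon(u,\nabla^1)$ and $e_v:=e_\epsilon(v,\nabla^2)$ are the abelian energy densities, and
$$e_w:=2|\nabla w|^2+\frac{P}{\epsilon^2},\qquad P:=|u-wv|^2+|v-\bar wu|^2.$$
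Thus $E_\epsilon(\phi,\nabla)=(2\pi)^{n-2}\mathcal F_\epsilon$, where
$$\mathcal F_\epsilon:=\int_\Sigma h\,(e_u+e_v+s^2e_w).$$

\begin{lemma}
Among configurations of degree $(1,0)$, the functional $\mathcal F_\epsilon$ has a smooth minimizer with $|w|\le1$. The corresponding pair \eqref{ansatz} solves \eqref{EL}.
\end{lemma}

\begin{proof}
Where $\rho:=|u|^2+|v|^2$ is positive, $P$ equals $\rho\,|w-2u\bar v/\rho|^2$ plus a term independent of $w$, and $|2u\bar v/\rho|\le1$. Hence replacing $w$ by $w/\max\{1,|w|\}$ does not increase $e_w$, and we can take a minimizing sequence with $|w|\le1$. After changes of gauge, the connections are bounded in $W^{1,2}$. The sections are bounded in $L^4$, and hence in $W^{1,2}$. A weak limit is a minimizer, and it is smooth in the Coulomb gauge by elliptic regularity.

The pairs \eqref{ansatz} are exactly the ones fixed by the following symmetries of $E_\epsilon$:
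\begin{itemize}
\item the translations $t\mapsto t+c$, combined with right multiplication of $\phi$ by $e^{-ijc_1\sigma_1}$;
\item the reflections $t_i\mapsto-t_i$ for $i\ge2$;
\item the reflection $t_1\mapsto-t_1$, combined with the action of $\diag(1,-1)$ on both $L_1\oplus L_2$ and $\C^2$.
\end{itemize}
The $L^2$ gradient of $E_\epsilon$ at a smooth fixed pair is fixed by the same symmetries (cf.\ \cite{Palais}). At the minimizer it is therefore an admissible variation, and so it vanishes.
\end{proof}

\subsection{Energy bounds}

\begin{lemma}\label{lem.lower}
A configuration of degree $(d_1,d_2)$ satisfies $\int e_u\ge2\pi|d_1|$ and $\int e_v\ge2\pi|d_2|$. If its degree is $(1,0)$, $|w|\le1$ and $\int(e_u+e_v)\le4\pi$, then
$$\int(e_v+e_w)\ge\tfrac16.$$
\end{lemma}

\begin{proof}
Let $y$ be a section of a line bundle $L\to\Sigma$ with curvature $-iB\,dx_1\wedge dx_2$. Then $\int|\nabla_\pm y|^2=\int(|\nabla y|^2\mp B|y|^2)$ and $\int B=2\pi\deg L$. Consequently,
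\begin{equation}\label{bogo}
2\pi|\deg L|\le\int\Big(|\nabla y|^2+\big|1-|y|^2\big|\,|B|\Big).
\end{equation}
With Young's inequality, this gives the first two bounds.

For the last one, note that
$$|v|(1-|w|^2)=|(v-\bar wu)+\bar w(u-wv)|\le\sqrt{2P}.$$
Hence $1-|w|^2\le\sqrt{2P}+|1-|v|^2|$, which yields $\epsilon^{-2}(1-|w|^2)^2\le8(e_v+e_w)$. The bundle $L_1\otimes\bar L_2$ has degree one, and its curvature satisfies $\epsilon^2\int B^2\le2\int(e_u+e_v)\le8\pi$. Set $X:=\int(e_v+e_w)$. By \eqref{bogo} with $y=w$ and the Cauchy--Schwarz inequality,
$$2\pi\le\tfrac12X+8\sqrt{\pi X}.$$
This fails for $X\le\frac16$.
\end{proof}

The next lemma allows us to replace a configuration by the vacuum outside a square.

\begin{lemma}\label{lem.cap}
Let $Q\subset\Sigma$ be a closed square of side $\ell\le\frac12$. Consider a smooth configuration on $Q$ with $|w|\le1$ and $\int_{\partial Q}(e_u+e_v+e_w)\le\kappa$. If $\epsilon$ is small in terms of $\ell$ and $\kappa$, then $u$ and $v$ have no zeros on $\partial Q$. Denoting their winding numbers by $d_1,d_2$, the configuration extends to one of degree $(d_1,d_2)$ on $\Sigma$ with
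$$\int_{\Sigma\setminus Q}(e_u+e_v+e_w)\le C\kappa\epsilon.$$
\end{lemma}

\begin{proof}
On $\partial Q$, the functions $|u|$ and $|v|$ have derivatives bounded in $L^2$, and they are $O(\epsilon)$-close to $1$ in $L^2$. So they are uniformly close to $1$ when $\epsilon$ is small. We trivialize $L_1,L_2$ along $\partial Q$ by $u/|u|$ and $v/|v|$, and extend them as trivial bundles over $\Sigma\setminus Q$. The resulting bundles have degrees $d_1$ and $d_2$.

In these trivializations, let $\alpha=(\alpha_1,\alpha_2)$ be the tangential components of the two connection forms, and let $y:=(u-1,v-1,w-1)$. With a prime denoting the derivative along $\partial Q$, we have
$$|\nabla^1u|^2\ge\big||u|'\big|^2+\alpha_1^2|u|^2,$$
and likewise for $v$. Moreover $|w'|\le|\nabla w|+|\alpha_1|+|\alpha_2|$ and $|w-1|\le C(\sqrt P+|u-1|+|v-1|)$. Hence
$$\int_{\partial Q}\Phi\le C\kappa,\qquad\text{where }\Phi:=\epsilon^{-2}|y|^2+|y'|^2+|\alpha|^2.$$

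Identify an outer collar of $\partial Q$ with $\partial Q\times[0,\epsilon]$ by a uniformly bi-Lipschitz map. At height $z$ in the collar, use the data $(1-z/\epsilon)y$ and $(1-z/\epsilon)\alpha$. Beyond the collar, use $u=v=w=1$ and the trivial connections. All three densities are at most $C\Phi$ on the collar and vanish beyond it, which gives the estimate. Finally, the sections are Lipschitz, while the connection forms and their curvatures are bounded. So the extension is of class $W^{1,2}$ in the Coulomb gauge.
\end{proof}

\begin{corollary}\label{cor.upper}
For every $q\in\Sigma$ we have
$$\limsup_{\epsilon\to0}\,\min\mathcal F_\epsilon\le2\pi h(q)\big(1+2s(q)^2\big).$$
\end{corollary}

\begin{proof}
Let $(u,\nabla^1)$ be the abelian vortex of degree one, centered at $q$, at scale $\epsilon$. It has $|u|\le1$ and energy $2\pi$, and its energy density decays exponentially \cite[Chapter III]{JT}. Take $v=1$, $\nabla^2=d$ and $w=u$. Then $e_v=0$, and the vortex equations give
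$$e_w=2|\nabla^1u|^2+\epsilon^{-2}(1-|u|^2)^2=2e_u.$$
We restrict this configuration to a fixed square centered at $q$ and apply Lemma \ref{lem.cap}.
\end{proof}

\subsection{Concentration}

\begin{proposition}\label{prop.conc}
Along a subsequence $\epsilon=1/j\to0$, the minimizers of $\mathcal F_\epsilon$ satisfy
$$(e_u+e_v+s^2e_w)\,dx\rightharpoonup^*\theta\,\delta_p$$
for some $p\in\Sigma$ and $\theta<4\pi$. Moreover,
\begin{equation}\label{theta}
\theta\ge2\pi+\tfrac16s(p)^2,\qquad h(p)\,\theta\le2\pi h(q)\big(1+2s(q)^2\big)\quad\text{for all }q\in\Sigma.
\end{equation}
\end{proposition}

\begin{proof}
By Corollary \ref{cor.upper} and \eqref{hs}, the measures subconverge to a limit $\nu$ with
$$\nu(\Sigma)\le2\pi\cdot\tfrac32\cdot\tfrac98<4\pi.$$
Fix $N\ge2$. By Fubini's theorem, for each $\epsilon$ we can translate the $N\times N$ grid of $\Sigma$ so that $e_u+e_v+e_w$ has integral at most $\kappa$ along its edges, with $\kappa$ independent of $\epsilon$. We apply Lemma \ref{lem.cap} to each cell $Q$, and then Lemma \ref{lem.lower} to the extension. This gives
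$$2\pi\sum_Q\big(|d_1(Q)|+|d_2(Q)|\big)\le\nu(\Sigma)+o(1)<4\pi.$$
Since $\sum_Qd_1(Q)=1$, some cell $Q$ has degree $(1,0)$. The extension from this cell is a competitor, so by minimality the energy outside $Q$ tends to zero. Thus $\nu$ is supported in a square of side $1/N$. As $N$ is arbitrary, $\nu=\theta\delta_p$ for some $p$.

The second inequality in \eqref{theta} is Corollary \ref{cor.upper}. Since $s$ is positive, each of the three densities concentrates at $p$, and so
$$\theta=\lim_{\epsilon\to0}\int\big(e_u+e_v+s(p)^2e_w\big)\ge2\pi+s(p)^2\liminf_{\epsilon\to0}\int(e_v+e_w).$$
The first inequality now follows from Lemma \ref{lem.lower}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.high}(ii) and (iii)}
By Proposition \ref{prop.conc}, the energy measures of the critical points \eqref{ansatz} subconverge to $\theta\,\mathcal H^{n-2}|_\Gamma$, where
$$\Gamma:=\{p\}\times(\R/2\pi\Z)^{n-2},\qquad2\pi<\theta<4\pi.$$
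The choice $a\equiv4$, $b\equiv1$ gives (ii).

If $n\ge4$, the functions $h$ and $s$ can be prescribed independently. The mean curvature vector of $\Gamma$ is $-\nabla\log h(p)$, so it suffices to arrange that $dh(p)\neq0$. Take
$$h:=1+10^{-3}\sin(2\pi x_1),$$
and choose $s=s(x_1)\in(0,\frac14]$ with $s(0)=10^{-2}$ and $s(\frac14)=s(\frac34)=\frac14$. If $p$ were a critical point of $h$, we would have $s(p)=\frac14$. Then \eqref{theta} with $q=0$ would give
$$6.287<(1-10^{-3})\big(2\pi+\tfrac1{96}\big)\le h(p)\,\theta\le2\pi(1+2\cdot10^{-4})<6.285,$$
a contradiction. This proves (iii). \qed

\begin{thebibliography}{99}

\bibitem{ABEKY} R. Auzzi, S. Bolognesi, J. Evslin, K. Konishi and A. Yung, \emph{Nonabelian superconductors: vortices and confinement in $\mathcal N=2$ SQCD}, Nuclear Phys. B 673 (2003).

\bibitem{BDW} A. Bertram, G. Daskalopoulos and R. Wentworth, \emph{Gromov invariants for holomorphic maps from Riemann surfaces to Grassmannians}, J. Amer. Math. Soc. 9 (1996).

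\bibitem{Bradlow} S. B. Bradlow, \emph{Special metrics and stability for holomorphic bundles with global sections}, J. Differential Geom. 33 (1991).

\bibitem{BW} F. E. Burstall and J. C. Wood, \emph{The construction of harmonic maps into complex Grassmannians}, J. Differential Geom. 23 (1986).

\bibitem{Calabi} E. Calabi, \emph{An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. 25 (1958).

\bibitem{EINOS} M. Eto, Y. Isozumi, M. Nitta, K. Ohashi and N. Sakai, \emph{Solitons in the Higgs phase: the moduli matrix approach}, J. Phys. A 39 (2006).

\bibitem{FLS} P. Forg\'acs, \'A. Luk\'acs and F. A. Schaposnik, \emph{Non-Abelian vortices with a twist}, Phys. Rev. D 91 (2015).

\bibitem{Hamilton} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem{HT} A. Hanany and D. Tong, \emph{Vortices, instantons and branes}, J. High Energy Phys. 07 (2003), 037.

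\bibitem{HJS} M.-C. Hong, J. Jost and M. Struwe, \emph{Asymptotic limits of a Ginzburg--Landau type functional}, in Geometric Analysis and the Calculus of Variations, International Press, 1996.

\bibitem{JT} A. Jaffe and C. Taubes, \emph{Vortices and Monopoles}, Birkh\"auser, 1980.

\bibitem{KM} F. R. Klinkhamer and N. S. Manton, \emph{A saddle-point solution in the Weinberg--Salam theory}, Phys. Rev. D 30 (1984).

\bibitem{Palais} R. S. Palais, \emph{The principle of symmetric criticality}, Comm. Math. Phys. 69 (1979).

\bibitem{PS} A. Pigati and D. Stern, \emph{Minimal submanifolds from the abelian Higgs model}, Invent. Math. 223 (2021).

\bibitem{SSU} L. M. Sibner, R. J. Sibner and K. Uhlenbeck, \emph{Solutions to Yang--Mills equations that are not self-dual}, Proc. Nat. Acad. Sci. U.S.A. 86 (1989).

\bibitem{Taubes80} C. H. Taubes, \emph{On the equivalence of the first and second order equations for gauge theories}, Comm. Math. Phys. 75 (1980).

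\bibitem{Taubes82} C. H. Taubes, \emph{The existence of a non-minimal solution to the $SU(2)$ Yang--Mills--Higgs equations on $\R^3$, I and II}, Comm. Math. Phys. 86 (1982).

\bibitem{Uhl} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\bibitem{VW} S. Venugopalan and C. T. Woodward, \emph{Classification of affine vortices}, Duke Math. J. 165 (2016).

\end{thebibliography}

\end{document}
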